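\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\A{\mathbb A}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\B#1{\mathbf{#1}}
\def\cal#1{\mathcal{#1}}
\def\fr#1{\mathfrak{#1}}
\def\ba{\boldsymbol\alpha}
\def\bg{\boldsymbol\gamma}
\def\D{\,\mathrm d}
\def\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\title[Forms in quadratically many variables]{Forms in quadratically many variables:\\ Weyl differencing in one block}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{11D72, 11P55, 11D45, 14G05}
\keywords{Forms in many variables, Hardy--Littlewood method, Manin's conjecture, rational lines}

\begin{document}

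\begin{abstract}
We show that, in the circle method over $\Q$, the exponential dependence on the degree can be confined to one block of variables. For a form of total degree $d$ which has degree $d_2$ in that block, $O(2^{d_2}d^2)$ variables suffice under a non-singularity condition. In this range we prove the Manin--Peyre conjecture for all smooth hypersurfaces of the corresponding class in the blow-up of projective space along a linear space, and an asymptotic formula for bihomogeneous forms. We also obtain the Hasse principle in $O(d^2)$ variables, and the density of rational lines in $O(d^3)$ variables, for a large class of smooth projective hypersurfaces. The new tool is a non-linear version of Davenport's shrinking lemma.
\end{abstract}

\maketitle

\section{Introduction}

Birch \cite{birch} proved that the integer zeros of a non-singular form of degree $d$ obey the Hardy--Littlewood asymptotic formula once there are more than $(d-1)2^d$ variables. Diao and Wurzinger \cite{DW} have recently shown that $2^{d+1}-3$ variables suffice. A linear bound is expected, and over $\mathbb F_q(t)$ Hase-Liu \cite{HL} needs only more than $2d(d-1)$ variables, provided that $q$ is large and the characteristic exceeds $d$. His proof rests on \'etale cohomology, for which no substitute is known over $\Q$. There one applies Cauchy's inequality until the form has become multilinear, so that Davenport's shrinking lemma can be used, and each application doubles the number of variables required. The resulting factor $2^d$ is present in the work of Schindler \cite{S1,S2} on bihomogeneous forms, of Mignot \cite{M1,M2} on hypersurfaces in toric varieties, and of Brandes \cite{FRF,Br} on rational lines.

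We show that multilinearity is unnecessary. Linearity in one block of variables is enough, and the degree in the other variables then costs only a polynomial factor. Throughout, $\B x$ has $n$ entries, $\B y$ has $m$ entries, and $d=d_1+d_2$ with $d_1,d_2\ge1$. Consider
\begin{equation}\label{1.1}
 f(w,\B x,\B y)=\sum_{j=0}^{d_2}w^j\Phi_j(\B x,\B y),
\end{equation}
where $\Phi_j\in\Z[\B x,\B y]$ is bihomogeneous of bidegree $(d_1+j,d_2-j)$. Thus $f(1,\B x,\B y)$ is an arbitrary form of degree $d$ having degree at most $d_2$ in $\B y$. The equation $f=0$ defines a hypersurface $\cal V$ in the blow-up of $\P^{n+m-1}$ along the linear space $\B x=\B 0$, whose exceptional divisor is given by $w=0$. A rational point of $\cal V$ is represented by four integer zeros of $f$ which are \emph{primitive}, in the sense that $\gcd(\B x)=\gcd(w,\B y)=1$. Its anticanonical height is
\begin{equation}\label{1.2}
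 H=|\B x|^{b}\max\{|w||\B x|,|\B y|\}^{a},\qquad\text{where}\quad a=m+1-d_2,\quad b=n-1-d_1.
\end{equation}
For an open subset $\cal U\subseteq\cal V$, let $N_{\cal U}(B)$ count the points of $\cal U(\Q)$ with $H\le B$. Our main result is the following.

\begin{thm}\label{T1}
Suppose that $\cal V$ is smooth, that $d_1\ge2$, and that
\[
 \min\{n,m\}>2^{d_2-1}d(d-1)+2.
\]
Then there is a dense Zariski-open subset $\cal U\subseteq\cal V$ such that
\[
 N_{\cal U}(B)=(c+o(1))\,B\log B,
\]
where $c$ is the constant predicted by Peyre \cite{P}.
\end{thm}

For fixed $d_2$, the Manin--Peyre conjecture therefore holds for \emph{every} smooth member of a complete linear system of degree $d$, in dimension $O(d^2)$. Mignot's results require the dimension to be exponential in $d$.

The theorem comes from an estimate for bihomogeneous forms. When $\Phi\in\Z[\B x,\B y]$ has bidegree $(d_1,d_2)$, put
\[
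 \rho(\Phi)=\operatorname{codim}\{(\B x,\B y)\in\A^{n+m}:\nabla_{\B y}\Phi(\B x,\B y)=\B 0\}.
\]
If $d_1\ge2$ and $\Phi$ defines a smooth hypersurface in $\P^{n-1}\times\P^{m-1}$, then $\rho(\Phi)\ge\min\{n,m\}-1$ by Lemma~\ref{L6.1} below.

\begin{thm}\label{T2}
Let $u\ge1$, and suppose that
\[
 \rho(\Phi)>2^{d_2-1}(d-1)(ud_1+d_2).
\]
Then there are a dense Zariski-open subset $\cal G\subseteq\A^n$ and a number $\nu>0$ with the following property. Uniformly for $1\le X\le Y^u$, the number of integer zeros of $\Phi$ with $\B x\in\cal G$, $|\B x|\le X$ and $|\B y|\le Y$ is
\[
 X^{n-d_1}Y^{m-d_2}\big(c_\Phi+O(\min\{X,Y\}^{-\nu})\big).
\]
\end{thm}

For $X=Y^u$, Schindler \cite{S1} requires both $\rho(\Phi)$ and its analogue for $\nabla_{\B x}$ to exceed $2^{d-2}\max\{2(d-1),ud_1+d_2\}$. In effect, we replace her factor $2^{d_1-1}$ by $d-1$. As in \cite{S2,Br}, the open set serves to accommodate very small $X$. We have nothing to say about the range $X>Y^u$. This does not affect Theorem~\ref{T1}, since only boxes with $X\le Y$ occur away from the exceptional divisor.

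The method also applies to smooth hypersurfaces in ordinary projective space. Let $F$ be an integer form of degree $d$ in $s$ variables $\B v=(\B x,\B y,\B z)$, where the block $\B z$ may be empty. Write $N_1(P)$ for the number of its integer zeros with $|\B v|\le P$. Write $N_2(P)$ for the number of integer pairs with $|\B v|,|\B v'|\le P$ on whose linear span $F$ vanishes.

\begin{thm}\label{T3}
Let $0\le t\le d_1$, and suppose that no monomial of $F$ has both degree at least $t$ in $\B x$ and degree greater than $d_2$ in $\B y$. Let $\Phi$ be the part of $F$ of bidegree $(d_1,d_2)$ in $(\B x,\B y)$.
\begin{enumerate}
\item[(a)] If $\rho(\Phi)>2^{t+d_2-1}d(d-1)$, then for some $\nu>0$ one has
\[
 N_1(P)=c_1P^{s-d}+O(P^{s-d-\nu}).
\]
If $F$ is also non-singular, then the hypersurface $F=0$ satisfies the Hasse principle and weak approximation.
\item[(b)] If $\rho(\Phi)>2^{t+d_2-1}d(d^2-1)$, then for some $\nu>0$ one has
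\[
 N_2(P)=c_2P^{2s-d(d+1)}+O(P^{2s-d(d+1)-\nu}).
\]
\end{enumerate}
\end{thm}

The constants $c_\Phi$, $c_1$ and $c_2$ are absolutely convergent products of local densities. They are positive when the respective equations have non-singular solutions over $\R$ and over every $\Q_p$.

For example, the case $t=d_2=1$ contains all forms
\[
 F=G(\B x)+G'(\B y)+y_1M_1(\B x)+\dots+y_nM_n(\B x),
\]
where $G$ and $G'$ are arbitrary forms of degree $d$, and the forms $M_j$ of degree $d-1$ have no common non-trivial zero. A general such $F$ is non-singular. Part (a) applies when $n>2d(d-1)$, and part (b) when $n>2d(d^2-1)$. The count of lines in \cite{FRF}, which applies to every non-singular form, needs more than $3\cdot2^d(d-1)(d+2)$ variables. At the other extreme $t=d_1$, our condition on the monomials is empty and the bound is again exponential. Thus we do not prove Birch's theorem in polynomially many variables for every non-singular form, and that problem remains open.

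After differencing in $\B y$ alone, one has to show that certain polynomials $\alpha G_i+g_i$ are rarely all close to integers. Here the $G_i$ are forms of degree $k$ whose zero locus has codimension $\rho$, and the $g_i$ are arbitrary of lower degree. We prove a saving $Z^{-\rho}$ unless $\alpha$ is close to a fraction with denominator at most $Z^{k+\eps}$. What matters is that the exponent is proportional to $\rho$. This is an analogue over $\Z$ of the codimension estimate in \cite{HL}, which likewise works with leading forms.

The use of high powers of a small quantity to reach the exponent $1/k$ goes back to Coppersmith \cite{C} and to Konyagin and Steger \cite{KS}. Stehl\'e \cite{St} applied it to real polynomials modulo one, and it is related to the method of Bombieri and Pila \cite{BP}. In several variables Coppersmith's method usually needs an independence hypothesis on its auxiliary polynomials (see \cite{BKS}). We avoid this by constructing an auxiliary linear functional instead, and examining the first degree in which it does not vanish.

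\textbf{Notation.} We write $|\B x|=\max|x_i|$ and $e(z)=e^{2\pi iz}$, and $\|\alpha\|$ is the distance from $\alpha$ to the nearest integer. Summation variables are integers. Implicit constants may depend on the integer forms under consideration and on fixed parameters such as $\eps$. They never depend on the box sizes, on $\alpha$, or on the real coefficients of terms of lower order.

\section{Weyl differences in one block}

Fix $\Phi$ of bidegree $(d_1,d_2)$ with $\rho=\rho(\Phi)\ge1$, and put $K=2^{d_2-1}$. Let $\cal G$ be the set of $\B x$ for which $\{\B y:\nabla_{\B y}\Phi(\B x,\B y)=\B 0\}$ is empty or has codimension at least $\rho$. This set is stable under non-zero scalings, and it is non-empty by the definition of $\rho$. It is also Zariski-open. For $d_2=1$ it is given by $\Phi(\B x,\cdot)\ne0$, and for $d_2\ge2$ the fibres are cones, so that their dimension is upper semicontinuous.

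For $\B h=(\B h_1,\dots,\B h_{d_2-1})$ put
\[
 \Gamma_j(\B x,\B h)=(\B h_1\cdot\nabla_{\B y})\cdots(\B h_{d_2-1}\cdot\nabla_{\B y})\frac{\partial\Phi}{\partial y_j}\qquad(1\le j\le m).
\]
These forms have bidegree $(d_1,d_2-1)$ in $(\B x,\B h)$, and on the diagonal $\B h_i=\B y$ they become $(d_2-1)!\,\partial\Phi/\partial y_j$. The codimension of a cone does not increase on restriction to a linear subspace. Hence the zero locus of the $\Gamma_j$ has codimension at least $\rho$ in $(\B x,\B h)$-space. When $d_2\ge2$, the same holds in $\B h$-space for each fixed $\B x\in\cal G$.

By a \emph{phase with leading coefficient $\alpha$} we mean a real polynomial $\phi=\alpha\Phi+\psi$, in which every monomial of $\psi$ either has degree less than $d_2$ in $\B y$, or has degree $d_2$ in $\B y$ and degree less than $d_1$ in $\B x$. The phase is \emph{pure} if only the first kind of monomial occurs. For $X,Y\ge1$ we consider
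\[
 \Sigma(\phi)=\sum_{|\B x|\le CX}\Big|\sum_{\B y}\omega_{\B x}(\B y/Y)\,e(\phi(\B x,\B y))\Big|.
\]
Here $C\ge1$ is fixed, and the $\omega_{\B x}$ are smooth functions supported in $[-C/2,C/2]^m$ whose derivatives of each order are bounded uniformly in $\B x$. Only finitely many of these derivatives will be used.

Differencing $\phi$ in $\B y$ with the shifts $\B h_1,\dots,\B h_{d_2-1}$ leaves a polynomial of degree at most one in $\B y$. The coefficient of $y_j$ in it is
\[
 \vartheta_j(\B x,\B h)=\alpha\Gamma_j(\B x,\B h)+g_j(\B x,\B h),
\]
where $g_j$ has total degree less than $d-1$, and vanishes if $\phi$ is pure.

\begin{lem}\label{L2.1}
Let $Z\ge1$ and $\eps>0$. Let $\cal N$ be the number of $(\B x,\B h)$ with $|\B x|\le CX$, $\omega_{\B x}\ne0$, $|\B h|\le CY$ and
\[
 \|\vartheta_j(\B x,\B h)\|\le Z^\eps/Y\qquad(1\le j\le m).
\]
Then
\[
 \Big(\frac{\Sigma(\phi)}{X^nY^m}\Big)^{K}\ll Z^{-\rho}+\frac{\cal N}{X^nY^{(d_2-1)m}}.
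\]
\end{lem}

\begin{proof}
By $d_2-1$ steps of Weyl differencing, the $K$-th power of the modulus of the inner sum is
\[
 \ll Y^{(K-d_2)m}\sum_{|\B h|\le CY}\Big|\sum_{\B y}\omega_{\B x,\B h}(\B y/Y)\,e(\vartheta_1y_1+\dots+\vartheta_my_m)\Big|,
\]
where $\omega_{\B x,\B h}$ is a product of translates of $\omega_{\B x}$ and its conjugate. By Poisson summation, the last sum over $\B y$ is $O(Y^m(1+Y\max_j\|\vartheta_j\|)^{-\rho/\eps})$. It remains to sum over $\B x$ and apply H\"older's inequality.
\end{proof}

\section{Geometry of numbers without multilinearity}

The usual procedure would now be to difference in $\B x$ as well. The next two lemmas allow us to bound $\cal N$ directly. The first shows that a small box contains only boundedly many solutions, unless $\alpha$ has a good rational approximation.

\begin{lem}\label{L3.1}
Let $G_1,\dots,G_m\in\Z[z_1,\dots,z_\rho]$ be forms of degree $k\ge1$ with no common non-trivial complex zero, and let $\eps>0$. There are numbers $J$ and $Z_0$, depending only on the $G_i$ and $\eps$, with the following property. Let $Z\ge Z_0$, $\delta>0$ and $\alpha\in\R$, and let $g_1,\dots,g_m$ be real polynomials of degree less than $k$. If at least $J$ integer points with $|\B z|\le Z$ satisfy
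\[
 \|\alpha G_i(\B z)+g_i(\B z)\|\le\delta\qquad(1\le i\le m),
\]
then there is an integer $q$ with $1\le q\le Z^{k+\eps}$ and $\|q\alpha\|\le\delta Z^\eps$.
\end{lem}

\begin{proof}
Suppose that there is no such $q$, so that in particular $\delta Z^\eps<1$. We may assume that $\alpha$ and the coefficients of the $g_i$ lie in $[0,1)$. The lattice
\[
 \{(q\delta,\,(q\alpha-a)Z^k):q,a\in\Z\}
\]
has determinant $\delta Z^k$, and by assumption each of its non-zero vectors has maximum norm greater than $\delta Z^{k+\eps}$. By Minkowski's second theorem there are linearly independent integer pairs $(q_1,a_1)$ and $(q_2,a_2)$ with
\begin{equation}\label{3.1}
 |q_j|\delta\le Z^{-\eps}\qquad\text{and}\qquad|q_j\alpha-a_j|Z^k\le Z^{-\eps}.
\end{equation}

Introduce indeterminates $\xi_1,\dots,\xi_m$, and grade $\R[\B z,\boldsymbol\xi]$ by giving each $z_l$ weight $1$ and each $\xi_i$ weight $k$. The integer polynomials
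\[
 L_{ij}=a_jG_i(\B z)-q_j\xi_i\qquad(1\le i\le m,\ j=1,2)
\]
are homogeneous of weight $k$. Over $\Q$ they generate the same ideal as the $G_i$ and the $\xi_i$. By the Nullstellensatz, this ideal contains every monomial of weight at least $D_0$, for some $D_0$ depending only on the $G_i$. By iteration, every monomial of weight $D\ge D_0$ is a rational linear combination of products of weight $D$ of the shape
\begin{equation}\label{3.2}
 p=p_0\,L_{i_1j_1}\cdots L_{i_rj_r},\qquad r>(D-D_0)/k,
\end{equation}
where $p_0$ is a monomial of weight less than $D_0$.

Fix an integer $D_1\ge D_0+k(D_0+2)/\eps$. Let $E$ be the number of monomials of weight at most $D_1$, and put $J=E(D_1+1)+1$. Take a set $\cal A$ of $J$ solutions. For $\B z\in\cal A$ let $\xi_i(\B z)$ be an integer nearest to $\alpha G_i(\B z)+g_i(\B z)$, so that $\xi_i(\B z)\ll Z^k$. To integers $c_{\B z}$ we attach the linear functional
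\[
 \Lambda(p)=\sum_{\B z\in\cal A}c_{\B z}\,p(\B z,\boldsymbol\xi(\B z))\qquad(p\in\R[\B z,\boldsymbol\xi]).
\]
There are at least $Z^J$ choices with $0\le c_{\B z}\le Z$. They give only $O(Z^{E(D_1+1)})$ different restrictions of $\Lambda$ to the monomials of weight at most $D_1$. For large $Z$ two of the restrictions coincide. On subtracting, we obtain integers $|c_{\B z}|\le Z$, not all zero, for which $\Lambda$ annihilates all these monomials.

Let $D>D_1$ be the least weight of a monomial not annihilated by $\Lambda$. Such a monomial exists and $D<J$, because a product of $J-1$ linear polynomials in $\B z$ can be made to vanish at all points of $\cal A$ except a prescribed one.

Now take a product $p$ of weight $D$ as in \eqref{3.2}, and form $\tilde p$ by replacing each factor $L_{ij}$ by
\[
 \tilde L_{ij}=L_{ij}+q_jg_i=(a_j-q_j\alpha)G_i+q_j(\alpha G_i+g_i-\xi_i).
\]
All monomials of $\tilde p-p$ have weight less than $D$, so $\Lambda(p)=\Lambda(\tilde p)$. By \eqref{3.1}, each $\tilde L_{ij}$ is $O(Z^{-\eps})$ at the points $(\B z,\boldsymbol\xi(\B z))$ with $\B z\in\cal A$. Since $r<J$ and $\eps r>D_0+2$, it follows that
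\[
 \Lambda(p)\ll Z^{1+D_0-\eps r}\ll Z^{-1}.
\]
But $\Lambda(p)$ is an integer, so it is zero when $Z$ is large. Thus $\Lambda$ annihilates every monomial of weight $D$, contrary to the choice of $D$.
\end{proof}

We pass to large boxes by averaging over dilated copies of a small one.

\begin{lem}\label{L3.2}
Let $G_1,\dots,G_m$ be integer forms of bidegree $(k_1,k_2)$ in $\B x\in\Z^n$ and $\B h\in\Z^{n'}$, where $k=k_1+k_2\ge1$ and we allow $k_2=n'=0$. Suppose that their zero locus has codimension at least $\rho\ge1$. Let $\eps>0$, and let $g_1,\dots,g_m$ be real polynomials of degree less than $k$. Suppose that
\[
 1\le Z\le\min\{X,Y\}\qquad\text{and}\qquad0<\delta\le Z^{-k-\eps}.
\]
Then for each $\alpha\in\R$ one of the following holds.
\begin{enumerate}
\item[(A)] The inequalities $\|\alpha G_i+g_i\|\le\delta$ $(1\le i\le m)$ have $O(X^nY^{n'}Z^{-\rho})$ integer solutions with $|\B x|\le X$ and $|\B h|\le Y$.
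\item[(B)] There is an integer $q$ with $1\le q\le Z^{k+\eps}$ and $\|q\alpha\|\le\delta Z^{k+\eps}X^{-k_1}Y^{-k_2}$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $Z$ is large. A general linear subspace of dimension $\rho$ meets the zero locus only at the origin. We can therefore fix integer matrices $B_1$ and $B_2$ such that the forms $G_i(B_1\B z,B_2\B z)$ in $\rho$ variables have no common non-trivial zero. Let $J$ be the number that Lemma~\ref{L3.1} attaches to these forms and to $\eta=\eps/4$.

Suppose that (A) fails with a sufficiently large constant, and take positive integers $\lambda\le X/Z$ and $\mu\le Y/Z$. Each solution can be written in at least $Z^\rho$ ways as
\[
 (\B x_0+\lambda B_1\B z,\ \B h_0+\mu B_2\B z)\qquad(|\B z|\le Z),
\]
and only $O(X^nY^{n'})$ base points $(\B x_0,\B h_0)$ occur. Hence some base point gives a solution for at least $J$ values of $\B z$. As a polynomial in $\B z$, the expression $\alpha G_i+g_i$ then has degree $k$ part $\ell\alpha G_i(B_1\B z,B_2\B z)$, where $\ell=\lambda^{k_1}\mu^{k_2}$. Lemma~\ref{L3.1} provides a reduced fraction $a_\ell/q_\ell$ with
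\begin{equation}\label{3.3}
 1\le q_\ell\le Z^{k+\eta}\qquad\text{and}\qquad|q_\ell\ell\alpha-a_\ell|\le\delta Z^\eta.
\end{equation}

Let $p$ be the least prime not dividing $q_1$. Then $p\ll\log Z$, so $p^k\le Z^\eta$. Starting from $\lambda=\mu=1$, multiply one of $\lambda$ and $\mu$ by $p$ at a time, until both are as large as permitted. We claim that $q_\ell=q_1$ and $a_\ell=\ell a_1$ throughout. Suppose that this holds for $\ell$, and let $\ell'\le p^k\ell$ be the next value. Then $|q_1\ell'\alpha-\ell'a_1|\le\delta Z^{2\eta}$, and \eqref{3.3} gives
\[
 |q_1a_{\ell'}-q_{\ell'}\ell'a_1|\le2\delta Z^{k+3\eta}<1.
\]
Thus $a_{\ell'}/q_{\ell'}=\ell'a_1/q_1$. Both fractions are reduced, which proves the claim. The final value satisfies $\ell\ge(pZ)^{-k}X^{k_1}Y^{k_2}$, and $|q_1\alpha-a_1|\le\delta Z^\eta/\ell$. This yields (B).
\end{proof}

For $Q,T\ge1$ put
\[
 \fr M(Q)=\{\alpha\in\R/\Z:\ \|q\alpha\|\le Q/T\text{ for some }1\le q\le Q\}.
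\]
We can now state our Weyl inequality.

\begin{prop}\label{P3.3}
Let $0<\kappa<\rho/(K(d-1))$, let $T=X^{d_1}Y^{d_2}$ and $1\le Q\le Y$, and let $\phi$ be a phase with leading coefficient $\alpha\notin\fr M(Q)$. Suppose either that $Q\le X$, or that $\phi$ is pure and $\omega_{\B x}=0$ for $\B x\notin\cal G$. Then
\[
 \Sigma(\phi)\ll X^nY^mQ^{-\kappa}.
\]
\end{prop}

\begin{proof}
Let $\eps$ be small and put $Z=Q^{1/(d-1+3\eps)}$, which we may assume to be large. By Lemma~\ref{L2.1} it suffices to show that
\begin{equation}\label{3.4}
 \cal N\ll X^nY^{(d_2-1)m}Z^{\eps m-\rho}.
\end{equation}
If $Z\le X$, apply Lemma~\ref{L3.2} to the $\Gamma_j$, with $k=d-1$, with $\delta=Z^\eps/Y$, and with box sizes $CX$ and $CY$. Alternative (B) would give $q\le Q$ and $\|q\alpha\|\le Z^{d-1+2\eps}/T\le Q/T$. So (A) holds, and \eqref{3.4} follows.

If $Z>X$, then $Q>X$, so that $\vartheta_j=\alpha\Gamma_j$ and only $\B x\in\cal G$ occur. Fix such an $\B x$. When $d_2=1$, some $q=|\Gamma_j(\B x)|\ll X^{d_1}\le Z^{d-1}$ is non-zero. If $\B x$ were counted by $\cal N$, we would have $\|q\alpha\|\le Z^\eps/Y\le Q/T$. Hence $\cal N=0$.

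When $d_2\ge2$, the $\Gamma_j$ are multilinear in $\B h$ and the classical argument applies. We subdivide the ranges of $\B h_i$ and of the $\alpha\Gamma_j$ modulo one, and take differences in each $\B h_i$ in turn. At the cost of a factor $O(Z^{\eps m})$, this replaces the conditions on $\B h$ by $|\B h|<Y$ and $\|\alpha\Gamma_j\|<1/Y$.

Davenport's lemma \cite[Lemma~12.6]{dav} concerns the number $N(H,\delta)$ of $\B h\in\Z^m$ with $|\B h|<H$ for which $\|(A\B h)_j\|<\delta$ for all $j$, where $A$ is a real symmetric matrix. It states that $N(H,\delta)\ll_m\theta^{-m}N(\theta H,\theta\delta)$ whenever $H\ge2$, $H\delta\le1$ and $0<\theta\le1$. We apply it to each $\B h_i$ in turn with $\theta=Z/Y$. At the cost of a factor $O((Y/Z)^{(d_2-1)m})$, we arrive at the conditions
\[
 |\B h|<Z,\qquad\|\alpha\Gamma_j(\B x,\B h)\|<Z^{d_2-1}Y^{-d_2}\qquad(1\le j\le m).
\]
Here $\Gamma_j(\B x,\B h)\ll Z^{d-1}$ and $Z^{d_2-1}Y^{-d_2}\le Z^{d-1}/T$. Since $\alpha\notin\fr M(Q)$, all $\Gamma_j(\B x,\B h)$ must vanish. Thus $\B h$ lies on a variety of bounded degree and codimension at least $\rho$, which leaves $O(Z^{(d_2-1)m-\rho})$ choices, uniformly in $\B x$. This proves \eqref{3.4}.
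\end{proof}

\section{Major and minor arcs}

We treat all our counting problems together. Let $\B f=(f_1,\dots,f_R)$ be integer polynomials in $s$ variables. Suppose that we are given a family of \emph{scalings} $(P_1,\dots,P_s;T)$ satisfying
\[
 \B f(P_1v_1,\dots,P_sv_s)=T\,\B f(\B v)\qquad\text{and}\qquad T\ge P_*\ge1,
\]
where $P_*=\min P_i$ is unbounded in the family. Put $\Pi=P_1\cdots P_s$. Fix a smooth, compactly supported, non-zero weight $\omega\ge0$, a residue class $\B v_0$ modulo $q_0$, and a dense Zariski-open set $\cal O\subseteq\A^s$. Let
\[
 S(\ba)=\sum_{\substack{\B v\in\cal O\\ \B v\equiv\B v_0\ (\mathrm{mod}\ q_0)}}\omega(v_1/P_1,\dots,v_s/P_s)\,e(\ba\cdot\B f(\B v)).
\]
Then $N_\omega=\int_{(\R/\Z)^R}S(\ba)\D\ba$ is the corresponding weighted number of zeros of $\B f$.

Given a non-singular integer $R\times R$ matrix $A$, our major arcs are
\[
 \fr N(Q)=\{\ba\in(\R/\Z)^R:A\ba\in\fr M(Q)^R\},
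\]
and the minor arcs $\fr n(Q)$ are their complement. We call the problem \emph{admissible} if, for some $A$, some $\theta>0$ and some $\kappa>\max\{2R,R/\theta\}$, one has
\begin{equation}\label{4.1}
 S(\ba)\ll\Pi Q^{-\kappa}\qquad(\ba\in\fr n(Q),\ 1\le Q\le T^\theta).
\end{equation}

\begin{lem}\label{L4.1}
For an admissible problem one has $N_\omega\ll\Pi T^{-R}$ and
\[
 \int_{\fr n(Q)}|S(\ba)|\D\ba\ll\Pi T^{-R}\big(Q^{2R-\kappa}+T^{R-\kappa\theta}\big)\qquad(1\le Q\le T^\theta).
\]
\end{lem}

\begin{proof}
The matrix $A$ preserves Haar measure on the torus, so $\fr N(Q)$ has measure $O((Q^2/T)^R)$. Cover $\fr n(Q)$ by $\fr n(T^\theta)$ and the sets $\fr N(2Q')\setminus\fr N(Q')$ with $Q'=2^iQ\le T^\theta$, and apply \eqref{4.1} on each. For the bound on $N_\omega$, take $Q=1$ and estimate trivially on $\fr N(1)$.
\end{proof}

\begin{lem}\label{L4.2}
The following problems are admissible, for every weight and every residue class.
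\begin{enumerate}
\item[(i)] The form $\Phi$ of Theorem~\ref{T2}, with $\B x$ and $\B y$ scaled by $X$ and $Y$, where $1\le X\le Y^u$, and with $\cal O$ given by $\B x\in\cal G$.
\item[(ii)] The polynomial \eqref{1.1}, provided that $\rho(\Phi_0)>Kd(d-1)$. Here $w$, $\B x$ and $\B y$ are scaled by $W\ge1$, $X\ge1$ and $Y=WX$. The set $\cal O$ is given by $w\ne0$ and $\B x\in\cal G$, where $\cal G$ is attached to $\Phi_0$.
\item[(iii)] The form $F$ of Theorem~\ref{T3}(a), with all variables scaled by $P$.
\item[(iv)] The system $f_i=F(\B v+i\B v')$ $(0\le i\le d)$ in the situation of Theorem~\ref{T3}(b), with all variables scaled by $P$.
\end{enumerate}
In the last two cases $\cal O$ is the whole space.
\end{lem}

\begin{proof}
The residue class causes no difficulty. In (i) and (ii) we replace $\B y$ by $\B y_0+q_0\B y$, and in (iii) and (iv) we do the same for all variables. This multiplies the leading coefficients below by a fixed positive integer $c$, and $c\alpha\in\fr M(Q/c)$ implies $\alpha\in\fr M(Q)$. We therefore suppress it.

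In (i) we have $T=X^{d_1}Y^{d_2}$ and take $\theta=1/(ud_1+d_2)$, so that $T^\theta\le Y$. The phase is pure, and by hypothesis Proposition~\ref{P3.3} allows some $\kappa>ud_1+d_2\ge2$. In (ii) we have the same $T$ and take $\theta=1/d$. For each $w$, the polynomial $\alpha f$ is a pure phase for $\Phi_0$, and Proposition~\ref{P3.3} allows some $\kappa>d$.

In (iii) and (iv) we have $T=P^d$ and take $\theta=1/d$. Let $\phi(\B v)$ be a real polynomial with degree $d$ part $\beta F$, each of whose monomials divides a monomial of $F$. We claim that
\begin{equation}\label{4.2}
 \sum_{\B v}\omega(\B v/P)e(\phi(\B v))\ll P^sQ^{-\kappa}\qquad\Big(0<\kappa<\frac{\rho(\Phi)}{2^tK(d-1)}\Big)
\end{equation}
whenever $1\le Q\le P$ and $\beta\notin\fr M(Q)$.

To see this, fix $\B z$ and difference $t$ times in $\B x$, with shifts $\B k_1,\dots,\B k_t$. This turns $\phi$ and $\Phi$ into polynomials $\tilde\phi$ and $\tilde\Phi$ in $\tilde{\B x}=(\B x,\B k_1,\dots,\B k_t)$ and $\B y$. The inequalities of H\"older and Cauchy give
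\[
 \Big|P^{-n-m}\sum_{\B x,\B y}\omega(\B v/P)e(\phi(\B v))\Big|^{2^t}\ll P^{-(t+1)n-m}\,\Sigma(\tilde\phi),
\]
where the weights on the right are products of translates of $\omega$. The differences annihilate all monomials of degree less than $t$ in $\B x$, and hence all those of degree greater than $d_2$ in $\B y$. Thus $\tilde\phi$ is a phase with leading coefficient $\beta$ for the form $\tilde\Phi$, which has bidegree $(d_1,d_2)$ in $(\tilde{\B x},\B y)$. When $1\le t\le d_1$, the restriction of $\tilde\Phi$ to $\B x=\B 0$ and $\B k_1=\dots=\B k_t=\B k$ is a positive multiple of $\Phi(\B k,\B y)$. Hence $\rho(\tilde\Phi)\ge\rho(\Phi)$, as is trivially the case for $t=0$. Proposition~\ref{P3.3} with $X=Y=P$ now gives \eqref{4.2}, and (iii) follows.

For (iv) we have $R=d+1$ and take $A=((i+j)^d)_{0\le i,j\le d}$. By the binomial theorem $A$ factors into two Vandermonde matrices and a diagonal matrix, so it is non-singular. If $\ba\in\fr n(Q)$, then $\beta=\sum_i(i+j)^d\alpha_i$ lies outside $\fr M(Q)$ for some $j$. Substitute $\B v=\B v''+j\B v'$ and fix $\B v''$. The polynomial
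\[
 \B v'\mapsto\sum_{i=0}^d\alpha_iF(\B v''+(i+j)\B v')
\]
is of the kind considered in \eqref{4.2}, and the hypothesis allows some $\kappa>d(d+1)$. Summing trivially over $\B v''$ completes the proof.
\end{proof}

\section{The main term}

For $\B r\in(\Q/\Z)^R$, let $S_{\B r}$ be the mean value over $\Z^s$ of the periodic function that equals $e(\B r\cdot\B f(\B v))$ when $\B v\equiv\B v_0\pmod{q_0}$, and zero otherwise. Put
\[
 I(\bg)=\int_{\R^s}\omega(\B v)e(\bg\cdot\B f(\B v))\D\B v,\qquad\fr S=\sum_{\B r}S_{\B r},\qquad\fr J(\omega)=\int_{\R^R}I(\bg)\D\bg.
\]
As in \cite{birch}, the minor arc bound also ensures convergence.

\begin{prop}\label{P5.1}
For an admissible problem, $\fr S$ and $\fr J(\omega)$ converge absolutely, and for some $\nu>0$ one has
\[
 N_\omega=\Pi T^{-R}\big(\fr S\fr J(\omega)+O(P_*^{-\nu})\big).
\]
\end{prop}

\begin{proof}
Let $q_i$ be the denominator of $(A\B r)_i$, and put
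\[
 h(\B r,\bg)=\max_i\,q_i\max\{1,|(A\bg)_i|\}.
\]
The set of pairs with $h\le Q$ has measure $O(Q^{2R})$ for the product of counting measure and Lebesgue measure. When $2Q^2<T$, the arcs of $\fr M(Q)$ around distinct fractions are disjoint. Hence $(\B r,\bg)\mapsto\B r+\bg/T$ maps this set bijectively onto $\fr N(Q)$.

For such a pair, $\B r$ has common denominator $q\ll Q^R$, and $|\bg|\ll Q$. The points outside $\cal O$ contribute $O(\Pi/P_*)$ to an exponential sum. Sorting $\B v$ into classes modulo $qq_0$ and comparing each sum with an integral, we obtain
\begin{equation}\label{5.1}
 S(\B r+\bg/T)=\Pi\big(S_{\B r}I(\bg)+O(Q^{R+1}/P_*)\big).
\end{equation}

Now fix a pair with $h=h(\B r,\bg)\ge2$, and let $P_*\to\infty$. Eventually $\B r+\bg/T\in\fr n(h/2)$, so \eqref{4.1} and \eqref{5.1} show that $S_{\B r}I(\bg)\ll h^{-\kappa}$. Since $\kappa>2R$, and $S_{\B 0}$ and $I(\B 0)$ are positive, both $\fr S$ and $\fr J(\omega)$ converge absolutely. Moreover, the pairs with $h>Q$ contribute $O(Q^{2R-\kappa})$ to their product. Together with Lemma~\ref{L4.1}, this gives
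\[
 \Pi^{-1}T^RN_\omega=\fr S\fr J(\omega)+O\big(Q^{3R+1}/P_*+Q^{2R-\kappa}+T^{R-\kappa\theta}\big).
\]
We take $Q$ to be a small power of $P_*$. For bounded $P_*$ the assertion is contained in Lemma~\ref{L4.1}.
\end{proof}

The factors have their usual meaning. By the Chinese remainder theorem, $\fr S$ is the product of the $p$-adic densities of zeros of $\B f$ in the given residue class. By Fourier inversion,
\[
 \fr J(\omega)=\lim_{\eta\to0}\,(2\eta)^{-R}\int_{|\B f(\B v)|\le\eta}\omega(\B v)\D\B v.
\]
Thus $\fr J$ is a positive Radon measure on the real zeros of $\B f$, which agrees with the Leray measure on the non-singular ones. The main term is positive if $\B f$ has a non-singular real zero at which $\omega>0$, and for each $p$ a non-singular zero in $\Z_p^s$ lying in the given class.

\section{Endgame}

\begin{proof}[Proof of Theorems~\ref{T2} and \ref{T3}]
Lemma~\ref{L4.2} and Proposition~\ref{P5.1} give the asymptotic formulae with smooth weights. Note here that the system in Lemma~\ref{L4.2}(iv) does count lines, since a binary form of degree $d$ with $d+1$ distinct projective zeros vanishes identically.

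In each case the equations are homogeneous of degree $d$, so $\fr J$ is homogeneous under dilations. The shell $1-\eta\le|\B v|\le1+\eta$ therefore has $\fr J$-measure $O(\eta)$. Our error terms depend on $\omega$ only through its support and finitely many derivatives. For smooth minorants and majorants of the indicator function of the unit cube which differ from it only in this shell, the errors thus grow at most like a power of $1/\eta$. Taking $\eta$ to be a small negative power of $P_*$ removes the weights.

Finally, let $F$ be non-singular and everywhere locally soluble. We may concentrate $\omega$ near any non-zero real zero, and choose the residue class to approximate non-zero $p$-adic zeros at finitely many primes. The main term is then positive, which proves the Hasse principle and weak approximation.
\end{proof}

For Theorem~\ref{T1} we must first relate $\rho$ to smoothness.

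\begin{lem}\label{L6.1}
Let $d_1\ge2$. If $\cal V$ is smooth, then $\rho(\Phi_0)\ge\min\{n,m\}-2$. If $\Phi$ defines a smooth hypersurface in $\P^{n-1}\times\P^{m-1}$, then $\rho(\Phi)\ge\min\{n,m\}-1$.
\end{lem}

\begin{proof}
Suppose that the first bound fails. Then the variety given by $\nabla_{\B y}\Phi_0=\B 0$ and $\Phi_1=0$ has a component of codimension at most $\min\{n,m\}-2$. This component is stable under separate scalings of $\B x$ and $\B y$, and is contained in neither $\B x=\B 0$ nor $\B y=\B 0$. It thus defines a subvariety of $\P^{n-1}\times\P^{m-1}$ of dimension at least $n$. The $n$ forms $\partial\Phi_0/\partial x_i$ have the ample bidegree $(d_1-1,d_2)$, so they have a common zero on it. By Euler's identity $\Phi_0$ vanishes there too, and with $w=0$ we obtain a singular point of $\cal V$. The second bound follows in the same way on omitting $\Phi_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
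By Lemma~\ref{L6.1}, the problem in Lemma~\ref{L4.2}(ii) is admissible. Let $\cal U$ be given by $w\ne0$ and $\B x\in\cal G$. In the notation \eqref{1.2} we have $a,b\ge2$ and
\[
 \Pi/T=X^{a+b}W^a,\qquad P_*=\min\{X,W\}.
\]
By Lemma~\ref{L4.1}, the number of integer zeros of $f$ in $\cal O$ with $|w|\ll W$, $|\B x|\ll X$ and $|\B y|\ll WX$ is
\begin{equation}\label{6.1}
 O(X^{a+b}W^a).
\end{equation}
This holds for all $X,W>0$, since $w$ and $\B x$ are non-zero on $\cal O$.

Let $\cal T$ be the smooth variety given by $f=0$, $\B x\ne\B 0$ and $(w,\B y)\ne\B 0$. On $\cal T(\R)$ put
\[
 \sigma=\log|\B x|,\qquad\tau=\log\max\{|w|,|\B y|/|\B x|\},
\]
so that $\log H=(a+b)\sigma+a\tau$. Our scalings translate $(\sigma,\tau)$ by $(\log X,\log W)$ and multiply the Leray measure by $X^{a+b}W^a$. The image of that measure in the $(\sigma,\tau)$-plane is therefore $\chi_\infty^*\,e^{(a+b)\sigma+a\tau}\D\sigma\D\tau$ for some constant $\chi_\infty^*\ge0$. Let $\chi_p^*$ be the $p$-adic density of the zeros of $f$ with $p\nmid\B x$ and $p\nmid(w,\B y)$, and put $\chi^*=\chi_\infty^*\prod_p\chi_p^*$. We identify $\chi^*/4$ below with Peyre's Tamagawa number, so this product converges.

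Fix $\eta>0$, and for $X,W\ge1$ let $\square=(\log X,\log W)+[0,\eta)^2$. We claim that the number of primitive zeros in $\cal O$ with $(\sigma,\tau)\in\square$ is
\begin{equation}\label{6.2}
 (\chi^*+o(1))\iint_\square e^{(a+b)\sigma+a\tau}\D\sigma\D\tau\qquad(\min\{X,W\}\to\infty).
\end{equation}
The region concerned arises by scaling a fixed bounded region, whose closure avoids $\B x=\B 0$ and $(w,\B y)=\B 0$, and whose boundary has Leray measure zero. So Proposition~\ref{P5.1}, applied to smooth minorants and majorants, counts the zeros in it which are primitive at all primes $p\le L$, for any fixed $L$.

It remains to bound the effect of the primes $p>L$. If $p\mid(w,\B y)$, then $(w/p,\B x,\B y/p)$ is again a zero in $\cal O$. If $p\mid\B x$, then so is $(pw,\B x/p,\B y)$. We apply \eqref{6.1} with $(X,W)$ replaced by $(X,W/p)$ and by $(X/p,pW)$, respectively. The zeros which fail to be primitive at some $p>L$ thus number
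\[
 \ll X^{a+b}W^a\sum_{p>L}(p^{-a}+p^{-b})\ll X^{a+b}W^a/L.
\]
Letting $L\to\infty$ proves \eqref{6.2}.

Integer points of $\cal O$ have $\sigma,\tau\ge0$. We tile this quadrant by squares of side $\eta$, and consider those contained in, or meeting, the triangle $(a+b)\sigma+a\tau\le\log B$. By \eqref{6.1}, the squares within any fixed distance of the axes contribute $O(B)$, both to the count and to the integral. To the others we apply \eqref{6.2}. The integral of $e^{(a+b)\sigma+a\tau}$ over the triangle is $B\log B/(a(a+b))+O(B)$, and the squares along the hypotenuse alter it by $O(\eta B\log B)$. Letting $B\to\infty$ and then $\eta\to0$, and recalling that each rational point has four primitive representatives, we find that
\[
 N_{\cal U}(B)=\Big(\frac{\chi^*}{4a(a+b)}+o(1)\Big)B\log B.
\]

Finally, we compare the constant with Peyre's. The hypersurface $\cal V$ is ample and has dimension at least three. By the Lefschetz theorem, its geometric Picard group is freely generated by the pullback $\cal L$ of the hyperplane class of $\P^{n-1}$ and the divisor $\cal E$ given by $w=0$. The Galois action is trivial. Both classes are effective, and neither is big, since $\cal L$ comes from a fibration and $\cal E$ is contracted in $\P^{n+m-1}$. Hence they span the effective cone. As $-K_{\cal V}=(a+b)\cal L+a\cal E$, Peyre's cone constant is $1/(a(a+b))$.

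The variety $\cal T$ is a universal torsor over $\cal V$ for the action $(w,\B x,\B y)\mapsto(\mu\lambda^{-1}w,\lambda\B x,\mu\B y)$. At each place $v$, its Leray measure divided by the local height decomposes into Peyre's local measure on $\cal V(\Q_v)$ and the measure $|\lambda\mu|_v^{-1}\D\lambda\D\mu$ on the fibres (see \cite{Sal}, and \cite{M1} for hypersurfaces in toric varieties). Write $\varpi_v$ for the total mass of Peyre's local measure. The primitive $p$-adic zeros have local height $1$ and form a principal $(\Z_p^\times)^2$-bundle over $\cal V(\Q_p)$. Thus $\chi_p^*=(1-1/p)^2\varpi_p$. Each real fibre has four components, on each of which the fibre measure is $\mathrm d\sigma\D\tau$. Thus $\chi_\infty^*=4\varpi_\infty$. It follows that
\[
 \frac{\chi^*}{4a(a+b)}=\frac{\varpi_\infty}{a(a+b)}\prod_p\Big(1-\frac1p\Big)^2\varpi_p,
\]
which is Peyre's constant.
\end{proof}

\end{document}
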